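\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title[The relations among theta constants]
{The relations among theta constants\\are not generated in bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\begin{abstract}
The search for the algebraic relations among theta constants goes back to
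Riemann, whose quartic relations were conjectured to generate them all. We show
that there is no bound at all, independent of the genus, on the degrees of the
generators. For each even level and all large $g$, the ideal of relations has a
minimal generator of degree at least $g$, and the relations of degree less than
$g$ do not even define the correct scheme. For the classical constants with
half-integral characteristics, we write down a minimal relation in each of the
degrees $16,20,24,\ldots$ up to $g$. For the constants of the second order, we
determine the least degree of a relation up to a logarithmic factor: it is
greater than $g/2$ and is $O(g\log g)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Theta constants are the classical projective coordinates on the moduli space of
principally polarized abelian varieties. Given a genus $g$ and an even
\emph{level} $N\ge 2$, they are the functions
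\[
f_a(\tau)=\sum_{n\in\Z^g,\ n\equiv a\ (N)}\exp(\pi i\, n^\tp\tau n/N),
\qquad a\in(\Z/N)^g,
\]
on the Siegel upper half-space $\mathbb{H}_g$. Let $S$ be the polynomial ring
over $\C$ in variables $x_a=x_{-a}$. A \emph{relation} is a homogeneous element
of $S$ which vanishes under the substitution $x_a\mapsto f_a$. Let $I$ be the
ideal generated by the relations, and put $R=S/I$ and $X=\Proj R$. The variety
$X$ is a projective model of the moduli space $\mathcal{A}_g(N,2N)$. When $N=4$,
the $f_a$ span the same space as the usual constants
$\theta\left[\begin{smallmatrix}\epsilon\\ \delta\end{smallmatrix}\right](\tau)$
with half-integral characteristics. When $N=2$, they are the theta constants of
the second order.

\begin{theorem}[Main Theorem, informal version]
At no level is $I$ generated in degrees bounded independently of $g$. For large
$g$, relations of degree at least $g$ are required.
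\end{theorem}

The determination of $I$ is an old problem. For $N\ge4$, Riemann's quartic
relations cut out a locus having $X$ as an irreducible component (see
\cite{Mumford, FS2}). For $N=4$ they generate $I$ when $g\le 2$ (see the
introduction of \cite{FS1}), and it has been conjectured that they do so in every
genus; the conjecture is recorded in \cite[\S1]{FGS}. When $N$ is not a power of
$2$ the quartics are known to cut out extra components \cite{FS2}, but this
leaves open the possibility that finitely many further identities, valid in all
genera, would complete the list. Our results disprove the conjecture and rule out
this possibility, at every level.

\subsection{Theta constants and lattices}
\label{ss:lattices}

For an integer $k\times g$ matrix $A$ with rows $a_1,\ldots,a_k$, write
$x_A=x_{a_1}\cdots x_{a_k}$. For a symmetric matrix $T$, write
$q^T=\exp(\pi i\tr(T\tau)/N)$. Then
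\begin{equation}
\label{eq:product}
x_A(f)=\sum_{A'\equiv A\ (N)} q^{A'^\tp A'}.
\end{equation}
We call an integer matrix $A'$ with $A'^\tp A'=T$ a \emph{factorization} of $T$.
Thus the Fourier coefficients of a monomial count factorizations subject to a
congruence condition.

It is often better to think of $A$ as a $g$-tuple of columns. Call a lattice
$\Lambda\subset\R^k$ \emph{cubic} if it has an orthonormal basis. Such a basis is
unique up to order and signs. A tuple $y=(y_1,\ldots,y_g)\in\Lambda^g$ therefore
determines a monomial $x_{\Lambda,y}$, namely $x_A$, where $A$ is the matrix of
coordinates of $y$. By \eqref{eq:product}, $x_{\Lambda,y}(f)$ is the sum of
$q^{G(z)}$ over $z\in y+(N\Lambda)^g$, where $G(z)$ denotes the Gram matrix.

\subsection{Relations}
\label{ss:relations}

Here is the standard way of producing relations (compare
\cite[Ch.~II, \S6]{Tata}). Let $\Lambda_1,\Lambda_2\subset\R^k$ be cubic
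lattices, and put $M=\Lambda_1+\Lambda_2$ and $L=\Lambda_1\cap\Lambda_2$. Suppose
that $NM\subset L$, and let $y\in L^g$. For $i=1,2$, the set $y+(NM)^g$ is a
finite union of cosets of $(N\Lambda_i)^g$ in $\Lambda_i^g$. Let $P_i$ be the sum
of the monomials $x_{\Lambda_i,z}$ over representatives $z$ of these cosets. Both
$P_1(f)$ and $P_2(f)$ equal the sum of $q^{G(z)}$ over $z\in y+(NM)^g$, so
\begin{equation}
\label{eq:two}
P_1-P_2\in I.
\end{equation}
Riemann's relations are the case where $\Lambda_1=\Z^4$ and $\Lambda_2$ is
spanned by
\begin{equation}
\label{eq:hadamard}
\tfrac12(1,1,1,1),\quad \tfrac12(1,1,-1,-1),\quad
\tfrac12(1,-1,1,-1),\quad \tfrac12(1,-1,-1,1).
\end{equation}

\subsection{The main theorem}

Let $J_e\subset I$ be the ideal generated by the relations of degree less than
$e$. Let $p$ be the point at which all the coordinates but $x_0$ vanish. It lies
on $X$, as one sees by letting $\tau$ tend to infinity along the imaginary scalar
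matrices. We say that a form $F$ \emph{lies in $J_e$ near $p$} if $uF\in J_e$ for
some form $u$ with $u(p)\ne0$.

\begin{theorem}[Main theorem]
\label{thm:main}
Let $N\ge2$ be even, and let $g$ be sufficiently large in terms of $N$. There is
a relation of degree $\lceil 16N^2g\log_2 g\rceil$ which does not lie in $J_g$
near $p$. Consequently:
\begin{enumerate}
\item every homogeneous generating set of $I$ has a member whose degree lies
between $g$ and $\lceil 16N^2g\log_2 g\rceil$;
\item $X$ is not a scheme-theoretic intersection of hypersurfaces of degree less
than $g$.
\end{enumerate}
\end{theorem}

The relation here is found by counting. When $N$ is divisible by $4$, and so in
particular in the classical case, minimal relations can be written down, and the
genus need not be very large.

\begin{theorem}
\label{thm:explicit}
Suppose that $4\mid N$ and $4\le n\le g/4$. There is an explicit relation of the
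form \eqref{eq:two}, of degree $4n$, which does not lie in $J_{4n}$ near $p$.
Thus $I$ has a minimal generator in each of the degrees
$16,20,\ldots,4\lfloor g/4\rfloor$.
\end{theorem}

\subsection{Theta constants of the second order}

For $N=2$ the equations of $X$ are the starting point of the Schottky--Jung
approach to the Schottky problem \cite[\S\S3--4]{Gr2}. There are none for
$g\le2$, there is a single one, of degree $16$, for $g=3$ \cite{GG}, and Freitag
and Oura \cite{FO} found one of degree $24$ for $g=4$. Grushevsky \cite{Gr1}
computed the degree of $X$ in every genus, and used it to give a finite procedure
for finding the equations. We locate the degree in which they begin.

\begin{theorem}
\label{thm:second}
Let $N=2$. There is no non-zero relation of degree at most $g/2$. Hence, for
large $g$, the least degree $\alpha(g)$ of a hypersurface containing $X$
satisfies
\[
g/2<\alpha(g)\le\lceil 64\,g\log_2 g\rceil .
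\]
\end{theorem}

The upper bound is contained in Theorem~\ref{thm:main}. At this level, then,
equations of bounded degree fail to define $X$ even as a set.

\begin{remark}
All of our bounds on the largest degree of a minimal generator are lower bounds,
and we do not know its true order of growth. For $N\ge4$ we make no claim about
set-theoretic equations.
\end{remark}

\subsection{Outline of proof}

We compare two facts: many monomials of degree less than $g$ occur in no
relation, and the ring $R$ is too small for this to persist in degree about
$g\log g$.

In \S\ref{s:rigid} we show that a monomial occurs in no relation if it comes from
a Gram matrix with essentially one factorization. We then turn this into a
criterion for a relation not to follow from relations of lower degree. The
criterion is modelled on the indispensable monomials of toric ideals \cite{ATY},
with Fourier indices in the role of multidegrees. Decompositions of a Fourier
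index into matrices of rank one were used by Freitag and Salvati Manni \cite{FS1}
to study the normality of $X$ at the boundary.

In \S\ref{s:hilbert} we bound the Hilbert function of $R$. This is the only
section that relies on results from the literature. In \S\ref{s:main} we choose
exponentially many characteristics with no short linear dependence, and show that
the product of any fewer than $g$ of the corresponding variables occurs in no
relation. Theorem~\ref{thm:main} follows.

The last two sections are independent of each other, and their arguments do not
use \S\S\ref{s:hilbert}--\ref{s:main}. In \S\ref{s:graphs} we prove
Theorem~\ref{thm:explicit} by placing a copy of \eqref{eq:hadamard} at each
vertex of a bipartite graph. In \S\ref{s:second} we prove the lower bound of
Theorem~\ref{thm:second}. The range $2k\le g$ treated there is the one in which
Freitag \cite{Freitag} describes the linear relations among theta series of
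weight $k/2$, and the method of reading off relations from Fourier coefficients
of rank $k$ comes from his theory of singular modular forms. We give a direct
argument which does not use his results.

\subsection{Notation and conventions}

The piece of degree $k$ of a graded ring $R$ is $R^{(k)}$. Lattices have full
rank in the ambient Euclidean space, and $L^*$ is the dual of $L$. A monomial
\emph{occurs} in a polynomial if its coefficient there is non-zero.

\section{Rigid matrices and isolated monomials}
\label{s:rigid}

This section contains our criterion for minimality
(Proposition~\ref{prop:criterion}) and the lemmas that allow us to check it.

\subsection{The criterion}

Let $m$ be a monomial in the variables other than $x_0$. We say that $m$ is
\emph{isolated} if none of the monomials $x_0^jm$, for $j\ge0$, occurs in a
relation.

\begin{proposition}
\label{prop:criterion}
Let $F$ be a form, and let $m$ be a monomial which occurs in $F$ and is not
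divisible by $x_0$. If every divisor of $m$ of degree less than $e$ is isolated,
then $F$ does not lie in $J_e$ near $p$.
\end{proposition}

\begin{proof}
A monomial occurring in an element of $J_e$ is divisible by a monomial occurring
in a relation of degree less than $e$. By the hypothesis, therefore, no monomial
$x_0^jm'$ with $m'\mid m$ occurs in an element of $J_e$.

Among the monomials $x_0^im'$ with $m'\mid m$ which occur in $F$, choose one with
$\deg m'$ least. Let $u$ be a form of degree $s$ with $u(p)\ne0$, so that $x_0^s$
occurs in $u$. The only monomial of $F$ dividing $x_0^{i+s}m'$ is $x_0^im'$.
Hence $x_0^{i+s}m'$ occurs in $uF$, and $uF\notin J_e$.
\end{proof}

Call an integer matrix $A$ \emph{rigid} if every factorization of $A^\tp A$, with
any number of rows, is obtained from $A$ by inserting zero rows, permuting rows
and changing the signs of rows.

\begin{lemma}
\label{lem:isolated}
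If $A$ is rigid and none of its rows is zero modulo $N$, then $x_A$ is isolated.
\end{lemma}

\begin{proof}
Let $A$ have $t$ rows and put $T=A^\tp A$. By \eqref{eq:product} and rigidity,
$x_0^jx_A$ is the only monomial of degree $t+j$ in whose Fourier expansion $q^T$
has non-zero coefficient. So it cannot occur in a relation.
\end{proof}

\subsection{Two lemmas on lattices}

\begin{lemma}
\label{lem:factor}
Let $y=(y_1,\ldots,y_g)$ generate a lattice $L\subset\R^t$. The factorizations of
$G(y)$ with $k$ rows are the matrices $Uy$ with columns $Uy_1,\ldots,Uy_g$, where
$U$ is a real $k\times t$ matrix such that $U^\tp U=1$ and the rows of $U$ lie in
$L^*$. Every row of such a $U$ has length at most $1$.
\end{lemma}

\begin{proof}
A tuple in $\R^k$ has Gram matrix $G(y)$ exactly when it is the image of $y$
under an isometric embedding $U:\R^t\to\R^k$. The image is integral exactly when
the rows of $U$ pair integrally with $L$. The squared lengths of the rows are the
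diagonal entries of the orthogonal projection $UU^\tp$.
\end{proof}

\begin{lemma}
\label{lem:lift}
Let $t<g$, let $\bar A$ be a $t\times g$ matrix over $\Z/N$, and let
$L\subset\Z^t$ be the inverse image of the span of its columns. Then $\bar A$ has
an integer lift whose columns generate $L$.
\end{lemma}

\begin{proof}
The statement is invariant under $\GL_t(\Z)\times\GL_g(\Z)$. We may therefore
assume that some lift is in Smith normal form, with diagonal entries
$d_1\mid d_2\mid\cdots\mid d_t$. Then $L=\bigoplus_i\gcd(d_i,N)\Z$. Add $N$ to
the entries in positions $(i,i+1)$ for $1\le i\le t$. The columns of the new lift
generate a sublattice of $L$, whose index in $\Z^t$ is the greatest common
divisor of the maximal minors. The non-zero maximal minors are among the numbers
$d_1\cdots d_jN^{t-j}$ with $0\le j\le t$. Given a prime $\ell$, let $j$ be the
number of $i$ with $v_\ell(d_i)\le v_\ell(N)$. The corresponding minor has
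valuation $\sum_i\min(v_\ell(d_i),v_\ell(N))$, which is the valuation of
$[\Z^t:L]$. So the sublattice is all of $L$.
\end{proof}

\section{The Hilbert function of $R$}
\label{s:hilbert}

We need an estimate for $\dim R^{(k)}$ which is uniform in both $g$ and $k$.

\begin{proposition}
\label{prop:hilbert}
For all $k\ge0$ we have $\dim R^{(k)}\le\bigl(16N^4g(k+g^2)\bigr)^{g^2}$.
\end{proposition}

Put $d=g(g+1)/2$, and let $\lambda$ be the Hodge class, that is, the class of the
bundle of modular forms of weight one. We use the following three results.
\begin{itemize}
\item (Igusa and Mumford; see \cite[Ch.~V]{Igusa} and the introduction of
\cite{FS1}.) The $f_a$ are modular forms of weight $1/2$ for the group
$\Gamma_g(N,2N)$, which contains the principal congruence subgroup of level $2N$.
They define a finite surjective morphism from the Satake compactification of
$\mathbb{H}_g/\Gamma_g(N,2N)$ to $X$.
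\item (Hirzebruch--Mumford proportionality; see \cite{vdG} and
\cite[\S5]{Gr1}.) The top self-intersection number of $\lambda$ on the
compactified moduli stack of principally polarized abelian varieties is
\[
\langle\lambda^d\rangle=d!\prod_{j=1}^g\frac{|\zeta(1-2j)|}{2\,(2j-1)!!}.
\]
\item (Chardin \cite{Chardin}.) The Hilbert function of an irreducible complex
projective variety of dimension $d$ and degree $\delta$ is at most
$\delta\binom{k+d}{d}$ in each degree $k$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:hilbert}]
By the first result, $X$ is irreducible of dimension $d$ and its hyperplane class
pulls back to $\lambda/2$. The index of $\Gamma_g(N,2N)$ in $\Sp_{2g}(\Z)$ is at
most $(2N)^{4g^2}$. Allowing a factor of $2$ for the automorphism $-1$ of an
abelian variety, we get
\[
\deg X\le 2\,(2N)^{4g^2}\,2^{-d}\langle\lambda^d\rangle .
\]
We have $|\zeta(1-2j)|=2(2j-1)!\,\zeta(2j)/(2\pi)^{2j}\le(2j-1)!$, so the $j$th
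factor of the product is at most $\frac12(2g)^j$. Hence
$\deg X\le(2N)^{4g^2}\,d!\,g^d$. Chardin's bound now gives
$\dim R^{(k)}\le(2N)^{4g^2}(g(k+d))^d$, and $d\le g^2$.
\end{proof}

\section{The ideal is not generated in degree less than $g$}
\label{s:main}

We now prove Theorem~\ref{thm:main}. Call a subset $B\subset(\Z/N)^g$
\emph{scattered} if, for integers $c_b$ indexed by $b\in B$,
\[
\sum_b c_b\,b=0\quad\text{and}\quad\sum_b c_b^2\le N^2
\qquad\Longrightarrow\qquad
c_b\equiv0\pmod N\ \text{ for all }b .
\]
The elements of a scattered set are non-zero and are distinct even up to sign.
They therefore index distinct variables, none of which is $x_0$. The theorem
rests on two propositions.

\begin{proposition}
\label{prop:big}
If $g$ is large in terms of $N$, there is a scattered set with at least
$2^{g/(2N^2)}$ elements.
\end{proposition}

\begin{proposition}
\label{prop:isolated}
If $B$ is scattered and $B'\subset B$ has fewer than $g$ elements, then
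$\prod_{b\in B'}x_b$ is isolated.
\end{proposition}

\subsection{Deduction of Theorem~\ref{thm:main}}

Take $B$ as in Proposition~\ref{prop:big}, and put
$k=\lceil16N^2g\log_2g\rceil$. Let $g$ be so large that $g>32N^4$, $k\le g^2$ and
$k\le|B|^{1/2}$. By Proposition~\ref{prop:hilbert},
\[
\dim R^{(k)}\le(32N^4g^3)^{g^2}<g^{4g^2}\le 2^{kg/(4N^2)}
\le(|B|/k)^k\le\binom{|B|}{k}.
\]
So there is a non-zero relation $F$ which is a linear combination of squarefree
monomials of degree $k$ in the variables $x_b$ with $b\in B$. Let $m$ be a
monomial occurring in $F$. By Proposition~\ref{prop:isolated}, all divisors of
$m$ of degree less than $g$ are isolated. By Proposition~\ref{prop:criterion},
$F$ does not lie in $J_g$ near $p$.

In any homogeneous generating set of $I$, the members of degree at most $k$
generate an ideal containing $F$, so they cannot all have degree less than $g$.
This is (1). The ideals $I$ and $J_g$ define different subschemes in every
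neighborhood of $p$, which gives (2). \qed

\subsection{Proofs of the two propositions}

The first is the greedy argument of Gilbert and Varshamov.

\begin{proof}[Proof of Proposition~\ref{prop:big}]
Let $B$ be a maximal scattered set. We claim that each $a\in(\Z/N)^g$ satisfies
an equation
\begin{equation}
\label{eq:greedy}
c_0\,a=\sum_{b\in B}c_b\,b,\qquad 0<c_0<N,\qquad \sum_b|c_b|\le N^2 .
\end{equation}
This is clear if $a\in B$. Otherwise some dependence shows that $B\cup\{a\}$ is
not scattered. The coefficient of $a$ in it is not $0$, since $B$ is scattered.
Nor is it $\pm N$, since the other coefficients would then vanish. This proves
the claim.

The right side of \eqref{eq:greedy} is a sum of $N^2$ elements of
$B\cup(-B)\cup\{0\}$, so it takes at most $(2|B|+1)^{N^2}$ values. For each of
these and each $c_0$, there are at most $\gcd(c_0,N)^g\le(N/2)^g$ solutions $a$.
Hence $2^g\le N(2|B|+1)^{N^2}$, and the result follows.
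\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolated}]
Let $B'=\{b_1,\ldots,b_t\}$, and let $\bar A$ be the matrix with rows $b_i$. By
Lemma~\ref{lem:lift}, it has a lift $A$ whose columns generate the inverse image
$L\subset\Z^t$ of its column span. (In the language of codes, $L$ is obtained by
Construction A \cite{CS}.) As $L\supset N\Z^t$, we have
\[
L^*=\Bigl\{\,c/N\ :\ c\in\Z^t,\ \sum_i c_ib_i=0\Bigr\}.
\]
Since $B$ is scattered, a vector of $L^*$ of length at most $1$ lies in $\Z^t$,
and so it is zero or is a standard basis vector up to sign.

By Lemma~\ref{lem:factor}, every factorization of $A^\tp A$ has the form $UA$,
where the rows of $U$ are vectors of this kind. Because $U^\tp U=1$, each
standard basis vector appears exactly once, up to sign. Thus $A$ is rigid, and
Lemma~\ref{lem:isolated} applies.
\end{proof}

\section{Minimal relations from bipartite graphs}
\label{s:graphs}

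In this section $N$ is divisible by $4$ and $4\le n\le g/4$. We prove
Theorem~\ref{thm:explicit} by constructing a Gram matrix with essentially two
factorizations, which have no row in common.

\subsection{The graph and its lattices}

Let $\Gamma$ be the graph with vertex set $\Z/2n$, with \emph{short} edges
$\{v,v+1\}$ and \emph{long} edges $\{v,v+3\}$. It is simple, connected and
$4$-regular, and it is bipartite with the even and odd vertices as its two
classes. Its edge set $E$ has $4n$ elements.

\begin{lemma}
\label{lem:cut}
If a set $W$ of vertices and its complement both have at least two elements, then
at least five edges leave $W$.
\end{lemma}

\begin{proof}
The short edges form a cycle through all the vertices. If $W$ consists of $s$
arcs of this cycle then $2s$ short edges leave it, so we may assume $s\le2$.

Suppose $s=1$. Passing to the complement and rotating, we may assume that
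$W=\{1,\ldots,l\}$ with $2\le l\le n$. Then the long edges $\{-2,1\}$,
$\{-1,2\}$, $\{l-1,l+2\}$ and $\{l,l+3\}$ also leave $W$.

Suppose $s=2$ and that no long edge leaves $W$. Then $W$ is invariant under
translation by $3$. This forces $3\mid n$, and $W$ or its complement is a residue
class modulo $3$. But then $s=2n/3\ge4$, a contradiction.
\end{proof}

For each vertex $v$, order the four edges at $v$ arbitrarily. Let
$h_{v,1},\ldots,h_{v,4}\in\R^E$ be the vectors \eqref{eq:hadamard}, supported on
these four edges. Each edge has one even and one odd endpoint. So the $h_{v,i}$
with $v$ even form an orthonormal basis $\cB_1$ of $\R^E$, and those with $v$ odd
form another, $\cB_2$. Let $\Lambda_1$ and $\Lambda_2$ be the cubic lattices that
they span, and put
\[
M=\Lambda_1+\Lambda_2,\qquad L=\Lambda_1\cap\Lambda_2=M^* .
\]
Vectors at adjacent vertices have inner product $\pm\frac14$, so $4M\subset L$.
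Also $2e\in L$ for each standard basis vector $e$ of $\R^E$.

\begin{lemma}
\label{lem:short}
The non-zero vectors of $M$ of length at most $1$ are the $\pm h_{v,i}$.
\end{lemma}

\begin{proof}
Write $u\in M$ as an integer combination of the $h_{v,i}$, and let $W$ be the set
of vertices $v$ at which the four coefficients have odd sum. A coordinate of $u$
lies in $\frac12+\Z$ if its edge leaves $W$, and lies in $\Z$ otherwise. The sum
of the coordinates of $u$ is an even integer, because this holds for each
$h_{v,i}$.

Now suppose $0<|u|\le1$. Then $u$ is not integral, as its coordinate sum is even.
So between one and four edges leave $W$. By Lemma~\ref{lem:cut}, these are the
four edges at a single vertex $v$. Thus $u$ has coordinates $\pm\frac12$ on these
edges and vanishes elsewhere. The number of minus signs is even, again because of
the coordinate sum. The eight such vectors are the $\pm h_{v,i}$.
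\end{proof}

\subsection{The relation}

Since $L$ has rank $4n\le g$, we can choose a tuple $y\in L^g$ which generates
it. As $NM\subset L$, the construction of \S\ref{ss:relations} gives a relation
$F=P_1-P_2$ of degree $4n$. Put $m=x_{\Lambda_1,y}$. In view of
Proposition~\ref{prop:criterion}, Theorem~\ref{thm:explicit} is a consequence of
the next two lemmas.

\begin{lemma}
The monomial $m$ is not divisible by $x_0$, and its proper divisors are isolated.
\end{lemma}

\begin{proof}
Let $A_i$ be the matrix of $y$ in the basis $\cB_i$, so that $m=x_{A_1}$. Each
$h\in\cB_1$ is a shortest vector of $L^*$, and hence is primitive. So
$\langle h,L\rangle=\Z$, and no row of $A_1$ is zero modulo $N$.

Consider a factorization $Uy$ of $G(y)$ with no zero rows. By
Lemmas~\ref{lem:factor} and~\ref{lem:short}, the rows of $U$ are among the unit
vectors $\pm h_{v,i}$. The projection $UU^\tp$ has ones on its diagonal, so it is
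the identity, and the rows of $U$ form an orthonormal basis. Vectors at adjacent
vertices are not orthogonal, and each edge must lie in the support of some row.
So exactly one endpoint of each edge carries rows of $U$. As $\Gamma$ is
connected, the rows are $\cB_1$ or $\cB_2$ up to order and signs. Thus the
factorization is $A_1$ or $A_2$ up to order and signs. These two matrices have no
row in common, even up to sign, because $y$ spans $\R^E$.

Now let $A$ consist of some but not all of the rows of $A_1$. Given a
factorization of $A^\tp A$, append the omitted rows. The result is a
factorization of $G(y)$ which contains a row of $A_1$, so it agrees with $A_1$ up
to zero rows, order and signs. Hence $A$ is rigid, and $x_A$ is isolated by
Lemma~\ref{lem:isolated}.
\end{proof}

\begin{lemma}
The monomial $m$ occurs in $F$.
\end{lemma}

\begin{proof}
It occurs in $P_1$, so it is enough to show that it does not occur in $P_2$.
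Suppose that $m=x_{\Lambda_2,z}$ with $z\in y+(NM)^g$. Matching up the variables
in the two monomials gives an orthogonal map $\sigma$ with
$\sigma\Lambda_2=\Lambda_1$ and $\sigma z_j-y_j\in N\Lambda_1$ for all $j$. We
have $z_j\in L$ and $N\Lambda_1=\sigma(N\Lambda_2)\subset\sigma L$, so
$y_j\in\sigma L$. Thus $L\subset\sigma L$. The two lattices have the same
covolume, so $\sigma L=L$ and $\sigma M=M$. It follows that
\[
\sigma y_j-y_j=\sigma(y_j-z_j)+(\sigma z_j-y_j)\in NM,
\]
and so $\sigma x-x\in4M$ for all $x\in L$.

Take $x=2e$, with $e$ a standard basis vector. Then $(\sigma e-e)/2$ lies in $M$.
Its length is less than $1$ unless it equals $-e$, and $-e\notin M$ by
Lemma~\ref{lem:short}. By the same lemma it is therefore zero. Hence $\sigma$ is
the identity, which is impossible as $\Lambda_1\ne\Lambda_2$.
\end{proof}

\section{There are no relations of small degree in the second order}
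\label{s:second}

Throughout this section $N=2$. Suppose, for a contradiction to
Theorem~\ref{thm:second}, that $F$ is a non-zero relation of degree $k$ with
$2k\le g$. We will find a sum of Fourier coefficients of $F$ in which all the
non-zero terms are equal.

\subsection{The identity satisfied by the coefficients}

Write $F=\sum\varphi(A)x_A$, where $A$ runs over the $k\times g$ matrices modulo
$2$ and $\varphi$ is invariant under permutations of the rows. We regard
$\varphi$ as a function on tuples $y\in(\Z^k)^g$. It depends only on $y$ modulo
$2$, and it is invariant under $\Orth_k(\Z)$. By \eqref{eq:product},
\begin{equation}
\label{eq:fourier}
\sum_{G(y)=T}\varphi(y)=0\qquad\text{for every }T.
\end{equation}
These properties are preserved when $\varphi(y)$ is replaced by $\varphi(yQ)$
with $Q\in\GL_g(\Z)$. We call this a \emph{change of columns}. Every element of
$\GL_g(\F_2)$ is induced by such a $Q$.

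Let $r$ be the largest dimension of a subspace of $\F_2^k$ spanned by a tuple in
the support of $\varphi$, and let $C$ be such a subspace of dimension $r$. Let
$L\subset\Z^k$ be its inverse image, so that $C=L/2\Z^k$. Put
\[
\cU=\{U\in\Orth_k(\R):\ 2\Z^k\subset UL\subset\Z^k\}.
\]
This is a finite set containing the identity.

\begin{lemma}
\label{lem:identity}
If $y\in L^g$ spans $L/2L$, then $\sum_{U\in\cU}\varphi(Uy)=0$.
\end{lemma}

\begin{proof}
Each term depends only on $y$ modulo $2L$. By Lemma~\ref{lem:lift}, applied in a
basis of $L$, we may assume that $y$ generates $L$. By \eqref{eq:fourier} and
Lemma~\ref{lem:factor}, the sum of $\varphi(Uy)$ over all orthogonal $U$ with
$UL\subset\Z^k$ vanishes. For such a $U$, the index of $UL$ in $\Z^k$ is
$2^{k-r}$. So the span $(UL+2\Z^k)/2\Z^k$ of $Uy$ modulo $2$ has dimension at
least $r$, with equality only if $2\Z^k\subset UL$. By the choice of $r$, the
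terms with $U\notin\cU$ are zero.
\end{proof}

The next lemma is where the level $2$ is special. It is a form of the familiar
fact that, in a simply laced root system, any two orthogonal bases consisting of
roots are conjugate under the Weyl group, up to signs.

\begin{lemma}
\label{lem:weyl}
Let $U\in\cU$, and put $\Lambda=U^{-1}\Z^k$ and $K=\Lambda+\Z^k$. Then
$2K\subset L$, and there is an orthogonal map $w$ such that $w\Lambda=\Z^k$ and
$wx-x\in2K$ for all $x\in L$. In particular $wL=L$, and
$\varphi(Uy)=\varphi(wy)$ for all $y\in L^g$.
\end{lemma}

\begin{proof}
By the definition of $\cU$ we have $2K\subset L\subset\Lambda\cap\Z^k=K^*$. Thus
all inner products in $K$ lie in $\frac12\Z$. If $\rho\in K$ is a unit vector,
the reflection $x\mapsto x-2\langle x,\rho\rangle\rho$ preserves $K$ and acts
trivially on $K^*/2K$. The same is then true of any product of such reflections.

Let $u_1,\ldots,u_k$ be an orthonormal basis of $\R^k$ contained in $K$, and
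suppose that $u_i$ is not a standard basis vector up to sign. There is then a
standard basis vector $e$ and a sign such that
$\langle u_i,\pm e\rangle=\frac12$. The vector $\rho=u_i-(\pm e)$ is a unit
vector of $K$, and its reflection sends $u_i$ to $\pm e$. It fixes every $u_l$
which is already a standard basis vector up to sign, since such a $u_l$ is
orthogonal to $u_i$ and hence also to $e$. Starting from an orthonormal basis of
$\Lambda$ and repeating this step, we obtain $w$.

Finally, $wL\subset L+2K=L$, and equality holds because $w$ is orthogonal. The
last assertion follows from $Uw^{-1}\in\Orth_k(\Z)$.
\end{proof}

\subsection{A partial Fourier transform}

The restriction of $\varphi$ to $L^g$ is a function on $C^g$. Let
$\chi_1,\ldots,\chi_j$ be linearly independent linear forms on $C$. For
$x\in C^j$ put $\chi(x)=(-1)^{\chi_1(x_1)+\cdots+\chi_j(x_j)}$, and for
$z\in C^{g-j}$ put
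\[
\psi(z)=\sum_{x\in C^j}\chi(x)\,\varphi(x,z).
\]
Choose a change of columns and forms $\chi_1,\ldots,\chi_j$ so that
$\psi(z)\ne0$ for some $z$ spanning $C$, with $j$ as large as possible. Such a
choice exists, since $j=0$ is allowed. Note that $j\le r\le k$.

\begin{lemma}
\label{lem:depends}
If $z,z'\in C^{g-j}$ both span $C$, and $\chi_i(z_l)=\chi_i(z'_l)$ for all
$i\le j$ and all $l$, then $\psi(z)=\psi(z')$.
\end{lemma}

\begin{proof}
Extend the $\chi_i$ to a basis $\chi_1,\ldots,\chi_r$ of the dual of $C$. We
identify a tuple $z$ with the $r\times(g-j)$ matrix having rows
$\omega_i=(\chi_i(z_l))_l$. It spans $C$ exactly when these rows are independent.
We must show that, for independent rows, $\psi$ depends only on
$\omega_1,\ldots,\omega_j$.

First suppose that $z'$ is obtained from $z$ by replacing one row $\omega_i$,
with $i>j$, by a vector $\omega_i'$ outside the span of
$\omega_1,\ldots,\omega_r$. Choose a basis of $\F_2^{g-j}$ whose first vector is
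$\omega_i'-\omega_i$ and whose other vectors span a hyperplane containing
$\omega_1,\ldots,\omega_r$. After the corresponding change of the last $g-j$
columns, we have $z=(0,z'')$ and $z'=(c,z'')$. Here $z''$ spans $C$, and $c$ is
killed by $\chi_1,\ldots,\chi_j$. By the maximality of $j$, the Fourier transform
of the function $x\mapsto\psi(x,z'')$ on $C$ is supported on the span of
$\chi_1,\ldots,\chi_j$. So this function is invariant under translation by $c$,
and $\psi(z)=\psi(z')$.

In general, the row spaces of $z$ and $z'$ have the same dimension $r$, and so
have a common complement. Its dimension is $g-j-r\ge r-j$. Choose $r-j$
independent vectors in it, and substitute them one at a time for the last $r-j$
rows of $z$. Each step is of the kind just treated. Doing the same to $z'$ leads
to the same matrix.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:second}}

Fix a tuple $z$ spanning $C$ with $\psi(z)\ne0$. Since $g-j\ge k$, we can lift it
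to a tuple $\tilde z\in L^{g-j}$ which spans $L/2L$. Regard the $\chi_i$ as
homomorphisms on $L$. Lemma~\ref{lem:identity} applies to $(x,\tilde z)$ for
every $x\in L^j$, so
\begin{equation}
\label{eq:final}
\sum_{U\in\cU}\ \sum_{x\in(L/2L)^j}\chi(x)\,\varphi(Ux,U\tilde z)=0 .
\end{equation}
Fix $U$, and take $\Lambda$, $K$ and $w$ as in Lemma~\ref{lem:weyl}. The quantity
$\varphi(Ux,U\tilde z)$ is unchanged when any $x_i$ is translated by an element
of $2\Lambda$. Hence the inner sum is zero if some $\chi_i$ is non-trivial on
$2\Lambda$.

Otherwise every $\chi_i$ vanishes on $2K=2\Lambda+2\Z^k$, and so is invariant
under $w$. As $w$ permutes $L/2L$, the inner sum is then
\[
\sum_{x\in(L/2L)^j}\chi(wx)\,\varphi(wx,w\tilde z)
=[2\Z^k:2L]^j\,\psi(w\tilde z)=[2\Z^k:2L]^j\,\psi(z).
\]
The last equality is Lemma~\ref{lem:depends}: the tuple $w\tilde z$ spans $L/2L$,
and hence $C$, and the $\chi_i$ take the same values on it as on $z$.

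The identity matrix falls under this second case. So the left side of
\eqref{eq:final} is a positive multiple of $\psi(z)$, which is a contradiction.
\qed

\end{document}
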